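\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rems}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\clN}{{\mathcal N}}
\newcommand{\clM}{{\mathcal M}}
\newcommand{\clR}{{\mathcal R}}
\newcommand{\clL}{{\mathcal L}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sflow}{\operatorname{sf}}
\newcommand{\jb}[1]{\langle #1\rangle}
\let\geq\geqslant
\let\leq\leqslant

\begin{document}

\begin{center}
OPERATOR PENCILS, HYPERBOLIC POLYNOMIALS\\ AND SPECTRAL SHIFT
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
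\end{center}
\vskip 1cm

{\small
Abstract.

We show that the spectral distributions of all real linear combinations of two self-adjoint elements of a finite von Neumann algebra are simultaneously approximated by those of two real symmetric matrices. No embeddability is assumed, and the statement is false for three elements. The families of distributions which occur are characterized by plurisubharmonicity. It follows that type II spectral shift functions of every order are limits of those of matrices. We deduce the optimal bound and the sign of the higher order spectral shift functions in semifinite algebras, and we prove the Bessis--Moussa--Villani conjecture and Hanner's inequality in von Neumann algebras of arbitrary type.
}
\vskip 1cm

\section{Introduction}

The spectral shift function of I.\,M.\,Lifshits \cite{Li} and M.\,G.\,Krein \cite{Kr} measures how much spectrum passes a given point when a self-adjoint operator $H$ is replaced by $H+V$. M.\,Sh.\,Birman and M.\,Z.\,Solomyak \cite{BS} expressed it as an average of spectral measures along the line $H+rV$. The higher order spectral shift functions, proposed by L.\,S.\,Koplienko \cite{Ko} and constructed in \cite{PSS}, govern the Taylor expansion of the trace along the same line. For semifinite von Neumann algebras the spectral shift function was constructed in \cite{CP,ADS}. Azamov, Carey, Dodds and Sukochev \cite{ACDS} then differentiated $f(H+rV)$ to all orders in this setting, proved the averaging formula, and identified spectral shift with spectral flow for $\theta$-summable $H$. Each of these type II results needed its own proof.

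The finest results on lines of matrices use the algebraic curve $\det(t+xH+yV)=0$. They include H.\,Stahl's proof \cite{St} of the Bessis--Moussa--Villani (BMV) conjecture and the tracial joint spectral measures of O.\,Hein\"avaara \cite{He}; see \cite{PS} for applications to the positivity of spectral shift on Hilbert space. Such results pass by approximation to algebras which embed in an ultraproduct of matrix algebras. Since the refutation of Connes' embedding conjecture \cite{JNVWY}, this is known to be a real restriction.

The main purpose of this paper is to remove the restriction for everything that can be read from the spectral distributions along a line. Let $H$ and $V$ be self-adjoint elements of an arbitrary von Neumann algebra with a faithful normal tracial state $\tau$. We prove in Section~\ref{S:two} that there are bounded sequences of real symmetric matrices $H_k,V_k$ such that
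\begin{equation}\label{F:intro}
  \lim_{k\to\infty}\tr f(xH_k+yV_k)=\tau\bigl(f(xH+yV)\bigr)
\end{equation}
for all $f\in C(\R)$ and all $x,y\in\R$, where $\tr$ is the normalized trace. We also solve the inverse problem. A family of measures is the family of distributions of a pencil $xH+yV$ precisely when its logarithmic potential has a plurisubharmonic extension of a specified kind (Theorem~\ref{T:main}). This is a form of the Lax conjecture for Fuglede--Kadison determinants. The number two is sharp, since for three operators the analogue of (\ref{F:intro}) fails (Section~\ref{S:three}).

The closest earlier result known to us is due to Bercovici, Collins, Dykema, Li and Timotin \cite{BCDLT}. They proved by Schubert calculus that Horn's inequalities hold in every finite factor, which amounts to (\ref{F:intro}) for the three operators $H$, $V$ and $H+V$. Collins and Dykema \cite{CD} had shown that allowing matrix coefficients in place of $x$ and $y$ gives a statement equivalent to Connes' conjecture. A link between Horn's problem and hyperbolic curves was found by Speyer \cite{Sp}.

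Our proof does not approximate the operators. It approximates their determinant. In Section~\ref{S:hyp} we use H\"ormander's estimate for the $\bar\partial$-equation to replace a high power of the Fuglede--Kadison determinant by a polynomial whose zeros are nearly real. This step follows the method used by Duval and Sibony \cite{DS} and Guedj \cite{Gu} to approximate positive currents by divisors. A homogeneous version of a device of de Bruijn \cite{dB} makes the zeros exactly real. The theorem of Helton and Vinnikov \cite{HV} then supplies the matrices.

The remaining sections contain applications. In Section~\ref{S:flow} we treat an unbounded $H$ affiliated with a semifinite algebra. We show that the spectral shift function is a limit of rescaled spectral flows of matrices, along the whole line and inside the essential spectrum as well as outside it. In Section~\ref{S:higher} we prove that the spectral shift function $\eta_n$ of order $n$ satisfies
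$$
  \|\eta_n\|_1\leq\frac{\tau(|V|^n)}{n!},
$$
and that $\eta_n\geq0$ if $n$ is even or $V\geq 0$. The constant is optimal; the estimate of \cite{PSS} has an unspecified constant depending on $n$. In Section~\ref{S:BMV} we obtain the BMV conjecture and Hanner's inequality without any assumption on the type of the algebra. The matrix input for Sections~\ref{S:higher} and~\ref{S:BMV} is due to Stahl and Hein\"avaara.

\section{Notations and Preliminaries}

Throughout, $\clN$ is a von Neumann algebra with a faithful normal semifinite trace $\tau$, and $\clL^p(\clN,\tau)=L^p(\clN,\tau)\cap\clN$. We call $(\clN,\tau)$ \emph{tracial} if $\tau(1)=1$. Apart from ultraproducts, all algebras act on separable Hilbert spaces. On matrices, $\Tr$ is the usual trace and $\tr$ is the normalized one.

The distribution $\mu^T$ of a self-adjoint element $T$ of a tracial algebra is defined by $\int f\,d\mu^T=\tau(f(T))$. For a probability measure $\mu$ on $\R$ we put
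$$
  G_\mu(t)=\int_\R\frac{d\mu(s)}{t+s},\qquad \im t>0.
$$
Weak convergence of probability measures to $\mu$ is equivalent to pointwise convergence of these transforms to $G_\mu$. For a tuple $A=(A_1,\ldots,A_m)$ and $z\in\C^m$ we write $z\cdot A=\sum z_jA_j$. The standard basis of $\R^m$ is $e_1,\ldots,e_m$.

\begin{lemma}\label{L:trunc}
Let $B^{(k)}$ be $m$-tuples of Hermitian matrices such that $\mu^{x\cdot B^{(k)}}$ converges weakly to a probability measure $\mu_x$ for each $x\in\R^m$. Suppose that $\mu_{e_j}$ is supported in a compact interval $I_j$, and let $\psi_j\colon\R\to I_j$ be the nearest point map. Then the tuples $(\psi_j(B_j^{(k)}))_{j\leq m}$ have the same limits $\mu_x$. They define a self-adjoint tuple $A$ in a tracial ultraproduct of matrix algebras with $\mu^{x\cdot A}=\mu_x$ for all $x$.
\end{lemma}

\begin{proof}
Fix $x$ and $\delta>0$. The proportion of eigenvalues of $B_j^{(k)}$ at distance at least $\delta$ from $I_j$ tends to zero. For large $k$ the replacement therefore changes $x\cdot B^{(k)}$ by the sum of a Hermitian matrix of norm at most $C\delta$ and one of normalized rank at most $\delta$. By the resolvent identity, the transform at $t$ changes by at most $C\delta(\im t)^{-2}+2\delta(\im t)^{-1}$. The new tuples are uniformly bounded, so their moments converge, and this gives the last assertion.
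\end{proof}

For $z\in\C^m$ let $\jb z=(1+|z|^2)^{1/2}$, and put
$$
  \rho(z)=\min_{a\in\R^m,\ |a|\leq1}\frac{|1+z\cdot a|}{\jb z},
  \qquad \Omega=\{z\in\C^m\colon \rho(z)>0\}.
$$
The function $\rho$ is continuous and $\rho(z)\leq\jb z^{-1}$, so $\{\rho\geq c\}$ is compact for every $c>0$. The open set $\Omega$ is star-shaped about $0$ and invariant under complex conjugation. If $\omega\in\R^m$ is a unit vector, then $\zeta\omega\in\Omega$ for all $\zeta$ in
$$
  \Pi=\C\setminus\{\zeta\in\R\colon|\zeta|\geq1\}.
$$

\begin{defn}\label{D:hyp}
Let $(\mu_x)_{x\in\R^m}$ be probability measures with $\mu_x$ supported in $[-|x|,|x|]$. The family is called hyperbolic if there is a plurisubharmonic function $u$ on $\C^m$ such that
\\ \mbox{\quad} (i) $u(z)\leq\log\jb z+C$ for some constant $C$;
\\ \mbox{\quad} (ii) $u$ is pluriharmonic on $\Omega$;
\\ \mbox{\quad} (iii) $u(\zeta x)=\int\log|1+\zeta s|\,d\mu_x(s)$ for $x\in\R^m$, $\zeta\in\C$, $|\zeta||x|<1$.
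\end{defn}

Since $\Omega$ is simply connected, $u=\re h$ on $\Omega$, where $h$ is holomorphic and $h(0)=0$. By (iii) and analytic continuation,
\begin{equation}\label{F:h}
  h(\zeta\omega)=\int\log(1+\zeta s)\,d\mu_\omega(s),\qquad \omega\in\R^m,\ |\omega|=1,\ \zeta\in\Pi.
\end{equation}
Thus $h$ is real at real points, and $h(\bar z)=\overline{h(z)}$. Comparing moments in (iii), we also see that $\mu_{r\omega}$ is the image of $\mu_\omega$ under $s\mapsto rs$.

The next lemma rests on the subharmonicity of the Fuglede--Kadison determinant, which is due to L.\,G.\,Brown \cite{Br}.

\begin{lemma}\label{L:FK}
Let $A$ be a self-adjoint $m$-tuple in a tracial algebra with $\|x\cdot A\|\leq|x|$ for $x\in\R^m$. Then the family $(\mu^{x\cdot A})$ is hyperbolic.
\end{lemma}

\begin{proof}
Let $T=1+z\cdot A$ and $u(z)=\tau(\log|T|)$. As $\eps\downarrow0$, the smooth functions $u_\eps=\frac12\tau(\log(T^*T+\eps))$ decrease to $u$. On a complex line $T=T_0+\zeta S$ we have
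$$
  \partial_\zeta\partial_{\bar\zeta}u_\eps
  =\frac\eps2\,\tau\bigl((T^*T+\eps)^{-1}S^*(TT^*+\eps)^{-1}S\bigr)\geq0.
$$
Since $u(0)=0$, the function $u$ is plurisubharmonic. Property (i) follows from $\|T\|\leq1+\sqrt2|z|$, and (iii) from the spectral theorem.

The numerical range of $T$ lies in the compact set $\{1+z\cdot a\colon |a|\leq1\}$, so $T$ is invertible for $z\in\Omega$. For such $z$ and small $w$, multiplicativity of the determinant gives
$$
  u(z+w)=u(z)+\re\tau\bigl(\log(1+T^{-1}(w\cdot A))\bigr).
$$
This proves (ii).
\end{proof}

\section{Approximation by hyperbolic polynomials}\label{S:hyp}

In this section $m$ is arbitrary, $(\mu_x)$ is a hyperbolic family, and $u$ and $h$ are as above. We first recall H\"ormander's estimate \cite[Theorem 4.4.2]{Ho}. Integrals over subsets of $\C^m$ are taken with respect to Lebesgue measure.

\begin{thm}\label{T:Horm}
Let $\varphi$ be plurisubharmonic on $\C^m$, and let $\alpha$ be a $\bar\partial$-closed $(0,1)$-form with $\int|\alpha|^2e^{-\varphi}<\infty$. Then $\bar\partial g=\alpha$ has a solution with
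$$
  \int|g|^2e^{-\varphi}\jb z^{-4}\leq\int|\alpha|^2e^{-\varphi}.
$$
\end{thm}

The point of the following lemma is that $Q$ does not depend on $N$.

\begin{lemma}\label{L:poly}
For every compact set $L\subset\Omega$ there is a product
$$
  Q(z)=\prod_{j=1}^D(1+z\cdot b_j),\qquad b_j\in\R^m,\ |b_j|\leq1,
$$
with the following property. For every integer $N\geq1$ there is a polynomial $p$ with real coefficients and of degree at most $N+D$ such that
\begin{equation}\label{F:poly}
  \left|\frac{p}{Qe^{Nh}}-1\right|\leq\frac12\quad\text{on }L.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $L$ is invariant under conjugation. Choose a compact neighbourhood $L'\subset\Omega$ of $L$, a number $c>0$ with $\rho\geq4c$ on $L'$, and a function $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\{\rho\geq c\}$. Let $a_1,\ldots,a_M$ be a $c$-net in the unit ball of $\R^m$, and put
$$
  \ell_j(z)=1+z\cdot a_j,\qquad \rho_1(z)=\min_j|\ell_j(z)|/\jb z.
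$$
Then $\rho\leq\rho_1\leq\rho+c$. Hence
\begin{equation}\label{F:gap}
  \rho_1\leq2c\ \text{ on the support of }\bar\partial\chi,\qquad \rho_1\geq4c\ \text{ on }L'.
\end{equation}

Let $k$ be a positive integer, to be fixed below. Put $Q=(\ell_1\cdots\ell_M)^k$, $D=kM$, $F=Qe^{Nh}$ and
$$
  \varphi=2Nu+2k\Bigl(\log\jb z+\max_j\sum_{i\neq j}\log|\ell_i|\Bigr).
$$
The function $\varphi$ is plurisubharmonic on $\C^m$, and $\varphi\leq2(N+D)\log\jb z+\mathrm{const}$. On $\Omega$ we have the identity
\begin{equation}\label{F:weight}
  |F|^2e^{-\varphi}=\rho_1^{2k},
\end{equation}
in which $N$ does not appear. By Theorem~\ref{T:Horm}, (\ref{F:gap}) and (\ref{F:weight}), the equation $\bar\partial g=F\bar\partial\chi$ has a solution with
$$
  \int|g|^2e^{-\varphi}\jb z^{-4}\leq(2c)^{2k}\int|\bar\partial\chi|^2.
$$
The function $p=\chi F-g$ is entire, and $\int|p|^2\jb z^{-2(N+D)-4}<\infty$. It is therefore a polynomial of degree at most $N+D$.

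Near $L'$ the function $g/F=1-p/F$ is holomorphic. Using (\ref{F:gap}) and (\ref{F:weight}) again, we get
$$
  \int_{L'}|g/F|^2=\int_{L'}|g|^2e^{-\varphi}\rho_1^{-2k}
  \leq4^{-k}\max_{L'}\jb z^4\int|\bar\partial\chi|^2.
$$
The mean value inequality gives $|1-p/F|\leq C2^{-k}$ on $L$, with $C$ independent of $k$ and $N$. We fix $k$ so that $C2^{-k}\leq1/2$. Finally, $F(\bar z)=\overline{F(z)}$, so (\ref{F:poly}) remains true when $p(z)$ is replaced by $\frac12\bigl(p(z)+\overline{p(\bar z)}\bigr)$.
\end{proof}

A real homogeneous polynomial $P(t,x)$ on $\R\times\R^m$ with $P(1,0)=1$ is called \emph{hyperbolic} if $P(\cdot,x)$ has only real zeros for every $x\in\R^m$.

\begin{thm}\label{T:hyp}
For every $\eps>0$ there is a hyperbolic polynomial $P$, of some degree $d$, such that
$$
  \left|\frac1d\,\frac{\partial_tP(t,\omega)}{P(t,\omega)}-G_{\mu_\omega}(t)\right|
  \leq3\eps\bigl(1+(\im t)^{-2}\bigr)
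$$
for all unit vectors $\omega\in\R^m$ and all $t$ with $\im t>0$.
\end{thm}

\begin{proof}
Apply Lemma~\ref{L:poly} to the compact set
$$
  L=\{0\}\cup\{\omega/t\colon\ \omega\in\R^m,\ |\omega|=1,\ \dist(t,[-1,1])\geq\eps\}\subset\Omega.
$$
Then $1/2\leq p(0)\leq 3/2$. Put $d=N+D$ and $P_0(t,x)=t^dp(x/t)/p(0)$. This is a real homogeneous polynomial of degree $d$ with $P_0(1,0)=1$. Fix a unit vector $\omega$. If $\dist(t,[-1,1])\geq\eps$, then
$$
  p(0)P_0(t,\omega)=(1+\theta_1(t))\,t^Ne^{Nh(\omega/t)}\prod_{j=1}^D(t+\omega\cdot b_j),
  \qquad|\theta_1(t)|\leq\tfrac12.
$$
In particular, all zeros of $P_0(\cdot,\omega)$ lie in the strip $|\im t|<\eps$. By (\ref{F:h}), the logarithmic derivative of $t^Ne^{Nh(\omega/t)}$ is $NG_{\mu_\omega}(t)$. Cauchy's estimate for $\log(1+\theta_1)$ now gives
\begin{equation}\label{F:P0}
  \left|\frac{\partial_tP_0(t,\omega)}{P_0(t,\omega)}-NG_{\mu_\omega}(t)\right|\leq\frac{D+1}\eps,
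  \qquad\im t\geq2\eps.
\end{equation}

Define
$$
  P(t,x)=\tfrac12\bigl(P_0(t+2i\eps|x|,x)+P_0(t-2i\eps|x|,x)\bigr).
$$
Only even powers of $i|x|$ survive in the Taylor expansion of the right hand side. Hence $P$ is a real homogeneous polynomial of degree $d$, and $P(1,0)=1$. The zeros $r_1,\ldots,r_d$ of $P_0(\cdot,\omega)$ are symmetric about the real axis, and the points $\beta_j=r_j-2i\eps$ lie in the lower half-plane. Therefore
$$
  P(t,\omega)=\tfrac12P_0(t+2i\eps,\omega)\,(1+\theta_2(t)),\qquad
  \theta_2(t)=\prod_{j=1}^d\frac{t-\bar\beta_j}{t-\beta_j}.
$$
In the upper half-plane $|\theta_2|<1$, so $P(\cdot,\omega)$ has no zeros there. Being real, it has only real zeros. By homogeneity, $P$ is hyperbolic.

The Schwarz--Pick lemma gives
$$
  |\theta_2'(t)|\leq\frac{1-|\theta_2(t)|^2}{2\im t}\leq\frac{|1+\theta_2(t)|}{\im t}.
$$
Together with (\ref{F:P0}) and $|G_{\mu_\omega}(t+2i\eps)|\leq1/\eps$, this yields
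$$
  \left|\frac1d\,\frac{\partial_tP(t,\omega)}{P(t,\omega)}-G_{\mu_\omega}(t+2i\eps)\right|
  \leq\frac1d\Bigl(\frac{2D+1}\eps+\frac1{\im t}\Bigr).
$$
Since $D$ does not depend on $N$, we can choose $N$ so that the right hand side is at most $\eps(1+(\im t)^{-1})$. It remains to note that $|G_{\mu_\omega}(t+2i\eps)-G_{\mu_\omega}(t)|\leq2\eps(\im t)^{-2}$.
\end{proof}

\section{Matrix models for pencils of two operators}\label{S:two}

We now take $m=2$. The following theorem, conjectured by P.\,Lax, was proved by Helton and Vinnikov \cite{HV}; for this formulation see \cite{LPR}.

\begin{thm}\label{T:HV}
Every hyperbolic polynomial of degree $d$ on $\R\times\R^2$ has the form $\det(t+x_1B_1+x_2B_2)$ with real symmetric $d\times d$ matrices $B_1$ and $B_2$.
\end{thm}

Our main result is the following.

\begin{thm}\label{T:main}
Let $(\mu_x)_{x\in\R^2}$ be probability measures with $\mu_x$ supported in $[-|x|,|x|]$. The following conditions are equivalent.
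\\ \mbox{\quad} (i) There is a self-adjoint pair $A$ in a tracial von Neumann algebra with $\mu^{x\cdot A}=\mu_x$ for all $x\in\R^2$.
\\ \mbox{\quad} (ii) The family $(\mu_x)$ is hyperbolic.
\\ \mbox{\quad} (iii) There are pairs $B^{(k)}$ of real symmetric matrices such that $\mu^{x\cdot B^{(k)}}\to\mu_x$ weakly for all $x\in\R^2$.
\\ In (iii), the spectrum of $B_j^{(k)}$ can be taken in the convex hull of the support of $\mu_{e_j}$.
\end{thm}

\begin{proof}
Assume (i). Since the trace is faithful, $\|x\cdot A\|\leq|x|$, and (ii) follows from Lemma~\ref{L:FK}.

Assume (ii). Let $P_k$ be the polynomial of Theorem~\ref{T:hyp} for $\eps=1/k$, and let $d_k$ be its degree. By Theorem~\ref{T:HV}, $P_k(t,x)=\det(t+x\cdot B^{(k)})$ for a pair $B^{(k)}$ of real symmetric matrices. For a unit vector $\omega$ and $\im t>0$,
$$
  \tr(t+\omega\cdot B^{(k)})^{-1}=\frac1{d_k}\,\frac{\partial_tP_k(t,\omega)}{P_k(t,\omega)}\longrightarrow G_{\mu_\omega}(t).
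$$
Thus $\mu^{\omega\cdot B^{(k)}}\to\mu_\omega$, and the case of general $x$ follows by dilation.

Lemma~\ref{L:trunc} shows that (iii) implies (i), and it also gives the last assertion.
\end{proof}

After rescaling, the theorem applies to any bounded pair.

\begin{cor}\label{C:model}
Let $H$ and $V$ be self-adjoint elements of a tracial von Neumann algebra. There are real symmetric matrices $H_k$ and $V_k$, with spectra in the convex hulls of the spectra of $H$ and $V$ respectively, such that (\ref{F:intro}) holds for all $f\in C(\R)$ and all $x,y\in\R$.
\end{cor}

\begin{rems}
It follows that every weakly closed condition on the distributions of the operators $xH+yV$ which holds for matrices holds in every tracial algebra. Horn's inequalities are conditions of this kind, so we recover their validity in finite factors, proved in \cite{BCDLT}. The corollary makes no claim about the individual mixed moments of $H$ and $V$.
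\end{rems}

\section{Pencils of three operators}\label{S:three}

Theorem~\ref{T:hyp} holds for any number of operators, but Corollary~\ref{C:model} does not. To show this we use the failure of Connes' conjecture \cite{JNVWY} in the following form.

\begin{thm}\label{T:MIP}
There are projections $P_1,\ldots,P_n$ in a tracial algebra $(\clN_0,\tau_0)$ such that no projections $Q_1,\ldots,Q_n$ in a tracial ultraproduct $(\clM,\tau')$ of matrix algebras satisfy $\tau'(Q_iQ_j)=\tau_0(P_iP_j)$ for all $i,j$.
\end{thm}

Indeed, by \cite{JNVWY} and the equivalence proved in \cite{DP}, some tracial algebra contains finitely many partitions of unity by projections whose second moments cannot be approximated by partitions of unity in matrix algebras. Projections in $\clM$ with the same second moments would again form partitions of unity, and these lift to the matrix algebras.

\begin{thm}\label{T:three}
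There is a self-adjoint triple $A$ in a tracial von Neumann algebra for which no triples $B^{(k)}$ of Hermitian matrices satisfy $\mu^{x\cdot B^{(k)}}\to\mu^{x\cdot A}$ for all $x\in\R^3$.
\end{thm}

\begin{proof}
Take $P_1,\ldots,P_n$ from Theorem~\ref{T:MIP}. In $M_n(\C)\otimes\clN_0$, with the trace $\tau=\tr\otimes\tau_0$ and matrix units $e_{ij}$, put
$$
  A_1=\sum_jj\,e_{jj}\otimes1,\qquad A_2=\sum_je_{jj}\otimes P_j,\qquad A_3=\frac1n\sum_{i,j}e_{ij}\otimes1.
$$
Suppose that the matrices $B^{(k)}$ exist. By Lemma~\ref{L:trunc}, an ultraproduct $(\clM,\tau')$ contains a triple $A'$ with $\mu^{x\cdot A'}=\mu^{x\cdot A}$ for all $x$. Since $\tau'$ is faithful, $A_2'$ and $q=A_3'$ are projections, $\tau'(q)=1/n$, and $A_1'=\sum_jjp_j$ with orthogonal projections $p_j$ of trace $1/n$.

Let $T$ and $W$ be real linear combinations of the $A_j$, let $T'$ and $W'$ be the corresponding combinations of the $A_j'$, and let $R=(T-z)^{-1}$. For $l\geq 1$, the coefficient of $x^l$ in $\tau((T+xW-z)^{-1})$ is
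$$
  (-1)^l\tau\bigl((RW)^lR\bigr)=\frac{(-1)^l}{l}\,\partial_z\tau\bigl((RW)^l\bigr).
$$
Since $\tau((RW)^l)$ vanishes at $z=\infty$, we conclude that
\begin{equation}\label{F:same}
  \tau'\Bigl(\bigl((T'-z)^{-1}W'\bigr)^l\Bigr)=\tau\Bigl(\bigl((T-z)^{-1}W\bigr)^l\Bigr),\qquad l\geq1.
\end{equation}

First take $T=A_1$. Compare the residues in (\ref{F:same}) for $l=1$ and the coefficients of $(j-z)^{-2}$ for $l=2$. We find that $\tau'(p_jW')$ and $\|p_jW'p_j\|_2$ have the same values as for the triple $A$. For $W=A_2$ this gives $\sum_j\|p_jA_2'p_j\|_2^2=\|A_2'\|_2^2$, so $A_2'$ commutes with every $p_j$. For $W=A_3$ it gives $\tau'(qp_jq)=n^{-2}$ and $\tau'((qp_jq)^2)=n^{-3}$, whence
$$
  \|qp_jq-q/n\|_2^2=n^{-3}-2n^{-3}+n^{-3}=0.
$$
So $v_j=\sqrt n\,p_jq$ satisfies $v_j^*v_j=q$, and a comparison of traces gives $v_jv_j^*=p_j$. Therefore $Q_j=v_j^*A_2'v_j$ is a projection in $q\clM q$.

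Now take $T=A_1+yA_2$ and $W=A_3$, and put $w=z-y$. Then
$$
  q(T'-z)^{-1}q=\frac1n\sum_j\Bigl(\frac{q-Q_j}{j-z}+\frac{Q_j}{j-w}\Bigr).
$$
The same formula holds for $A$ in the corner cut by $A_3$, which is isomorphic to $\clN_0$, with $P_j$ in place of $Q_j$. Both sides of (\ref{F:same}) are thus rational functions of $(z,w)$. Comparing the coefficients of $(j-w)^{-1}$ for $l=1$, and of $(i-z)^{-1}(j-w)^{-1}$ for $l=2$, we obtain
$$
  n\tau'(Q_j)=\tau_0(P_j),\qquad n\tau'((q-Q_i)Q_j)=\tau_0((1-P_i)P_j).
$$
Hence $n\tau'(Q_iQ_j)=\tau_0(P_iP_j)$. The projection $q$ lifts to projections in the matrix algebras, so $(q\clM q,n\tau')$ is itself a tracial ultraproduct of matrix algebras. This contradicts Theorem~\ref{T:MIP}.
\end{proof}

\section{Spectral shift and spectral flow}\label{S:flow}

In this section and the next, $(\clN,\tau)$ is semifinite, $H$ is a self-adjoint operator affiliated with $\clN$, possibly unbounded, and $V=V^*\in\clL^n(\clN,\tau)$ for an integer $n\geq1$.

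We recall what we need from \cite{ACDS}. The Wiener class $W_n(\R)$ consists of the functions $f(\lambda)=\int e^{is\lambda}\,d\nu_f(s)$ with $\int(1+|s|^n)\,d|\nu_f|<\infty$. For such $f$, the Taylor remainder is
$$
  R_n(f;H,V)=f(H+V)-\sum_{j=0}^{n-1}\frac1{j!}\,\frac{d^j}{dr^j}f(H+rV)\Big|_{r=0}.
$$
Let $\Sigma_n=\{t_j\geq0,\ t_0+\cdots+t_n=1\}$, with Lebesgue measure of total mass $1/n!$, and put
$$
  \Phi_n(s;H,V)=\int_{\Sigma_n}\tau\bigl(e^{ist_0(H+V)}Ve^{ist_1H}V\cdots Ve^{ist_nH}\bigr)\,dt.
$$
Iterating Duhamel's formula \cite[Lemma 5.2]{ACDS} and taking the trace under the integral \cite[Lemma 3.10]{ACDS}, we see that $R_n(f;H,V)\in\clL^1(\clN,\tau)$ and
\begin{equation}\label{F:Phi}
  \tau(R_n(f;H,V))=\int_\R(is)^n\Phi_n(s;H,V)\,d\nu_f(s).
\end{equation}
By H\"older's inequality, $|\Phi_n|\leq\tau(|V|^n)/n!$. Also $\Phi_n(0;H,V)=\tau(V^n)/n!$.

If a bounded sequence $a_k\in\clN$ converges strongly to $a$, and $b\in L^p(\clN,\tau)$ with $1\leq p<\infty$, then
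\begin{equation}\label{F:strong}
  \|a_kb-ab\|_p\to0.
\end{equation}
This follows from \cite[Lemma 2.5]{ACDS} by interpolation and density. In particular, $\Phi_n$ is continuous in $s$. For matrices, $\Phi_n$ is formed with the trace $\Tr$.

\begin{thm}\label{T:semi}
There are real symmetric matrices $H_k,V_k$ and numbers $c_k>0$ such that
\\ \mbox{\quad} (i) the spectrum of $V_k$ lies in the convex hull of the spectrum of $V$;
\\ \mbox{\quad} (ii) $c_k\Tr(|V_k|^n\psi(V_k))\to\tau(|V|^n\psi(V))$ for all $\psi\in C(\R)$;
\\ \mbox{\quad} (iii) $c_k\Phi_l(s;H_k,rV_k)\to\Phi_l(s;H,rV)$ for all $l\geq n$ and $r,s\in\R$.
\\ Consequently, for all $l\geq n$, $r\in\R$ and $f\in W_l(\R)$,
$$
  c_k\Tr R_l(f;H_k,rV_k)\longrightarrow\tau(R_l(f;H,rV)).
$$
\end{thm}

\begin{proof}
Suppose first that $\tau(1)<\infty$ and that $H$ is bounded. Take the matrices of Corollary~\ref{C:model} for the normalized trace, and let $c_k$ be $\tau(1)$ divided by their size. Then (i) and (ii) hold. The entire functions $c_k\Tr e^{is(H_k+rV_k)}$ of $(s,r)$ are locally uniformly bounded, and they converge on $\R^2$ to $\tau(e^{is(H+rV)})$. They therefore converge locally uniformly on $\C^2$. The function $\Phi_l$ is the Taylor remainder in $r$ divided by $(is)^l$, and it is entire. So (iii) holds, locally uniformly in $(s,r)$.

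In the general case, each spectral projection $E^H([-j,j])$ is the strong limit of an increasing sequence of $\tau$-finite projections. By a diagonal choice, there are $\tau$-finite projections $q_k\to1$ such that the operators $H^{(k)}=q_kHq_k$ are bounded and converge to $H$ in the strong resolvent sense. Put $V^{(k)}=q_kVq_k$. Then $V^{(k)}\to V$ strongly and, by (\ref{F:strong}), in $L^l(\clN,\tau)$ for each $l\geq n$. The Neumann series shows that $H^{(k)}+rV^{(k)}\to H+rV$ in the strong resolvent sense, so the corresponding unitary groups converge strongly. By (\ref{F:strong}), H\"older's inequality and dominated convergence,
$$
  \Phi_l(s;H^{(k)},rV^{(k)})\to\Phi_l(s;H,rV).
$$
The left hand side is unchanged if it is computed in $q_k\clN q_k$.

Moreover, $\tau(|V^{(k)}|^n\psi(V^{(k)}))\to\tau(|V|^n\psi(V))$ for $\psi=1$ and for $\psi(v)=v^l/|v|^n$, $l>n$. These functions span a dense subspace of $C[-\|V\|,\|V\|]$, so the convergence holds for all continuous $\psi$. The spectrum of $V^{(k)}$ in $q_k\clN q_k$ lies in the convex hull of the spectrum of $V$.

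Now apply the first part of the proof to $H^{(k)},V^{(k)}\in q_k\clN q_k$. Choose matrices for which the error is at most $1/k$ in (iii) for $n\leq l\leq k$ and $|r|,|s|\leq k$, and in (ii) for the first $k$ members of a dense sequence of functions $\psi$. This gives (i)--(iii). The last assertion follows from (\ref{F:Phi}) by dominated convergence.
\end{proof}

For Hermitian matrices $H_0$ and $H_1$, the spectral flow $\sflow(\lambda;H_0,H_1)$ is the number of eigenvalues of $H_1$ above $\lambda$ minus the number of eigenvalues of $H_0$ above $\lambda$. It is the spectral shift function of the pair. For $V\in\clL^1(\clN,\tau)$, let $\xi_{H+rV,H}$ be the spectral shift function of \cite{ADS}; see \cite[Theorem 6.1]{ACDS}.

\begin{cor}\label{C:flow}
Let $V\in\clL^1(\clN,\tau)$, and take $H_k,V_k,c_k$ from Theorem~\ref{T:semi} with $n=1$. For every $r\in\R$ and every $g\in C_0(\R)$,
$$
  c_k\int g(\lambda)\,\sflow(\lambda;H_k,H_k+rV_k)\,d\lambda\longrightarrow\int g(\lambda)\,\xi_{H+rV,H}(\lambda)\,d\lambda.
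$$
\end{cor}

\begin{proof}
For $g=f'$ with $f\in C_c^\infty(\R)$, this is Theorem~\ref{T:semi} together with Krein's formula. Such $g$ are dense in $C_0(\R)$, and the $L^1$-norms of the rescaled spectral flows are at most $|r|c_k\Tr|V_k|$, which is bounded in $k$.
\end{proof}

\section{Higher order spectral shift}\label{S:higher}

We recall the main theorem of \cite{He}, in the case of power functions.

\begin{thm}\label{T:Hein}
For any Hermitian matrices $A$ and $B$ there is a positive Borel measure $\mu$ on $\R^2\setminus\{0\}$ such that, for all $p>0$ and $x,y\in\R$,
$$
  \Tr(xA+yB)_+^p=p(p+1)\int(xa+yb)_+^p\,d\mu(a,b).
$$
\end{thm}

In particular $p(p+1)\int|b|^p\,d\mu=\Tr|B|^p$, so that $|b|\leq\|B\|$ almost everywhere. Also $xa+yb\geq0$ almost everywhere whenever $xA+yB\geq0$.

The sign statement in the next lemma is contained in \cite{He}. We need the estimates as well.

\begin{lemma}\label{L:matrix}
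Let $H$ and $V$ be Hermitian matrices and let $n\geq2$. There is a bounded, compactly supported function $\eta_n$ such that
$$
  \Tr R_n(f;H,V)=\int f^{(n)}\eta_n\,d\lambda,\qquad f\in C^\infty(\R).
$$
It satisfies $\|\eta_n\|_1\leq\Tr|V|^n/n!$, and $\eta_n\geq0$ if $n$ is even or $V\geq0$. For every Borel set $O$ and every $\delta>0$,
\begin{equation}\label{F:ui}
  \int_O|\eta_n|\,d\lambda\leq\frac n{(n-2)!}\Bigl(\Tr\bigl(|V|^{n-1}\min(|V|,\delta)\bigr)+\frac{|O|}\delta\Tr|V|^n\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu_\lambda$ be the measure of Theorem~\ref{T:Hein} for the pair $(H-\lambda,V)$. For $f\in C_c^\infty(\R)$ we have $(n-1)!\,f(x)=\int f^{(n)}(\lambda)(x-\lambda)_+^{n-1}d\lambda$, and hence
\begin{equation}\label{F:spline}
  \Tr f(H+rV)=\frac n{(n-2)!}\int f^{(n)}(\lambda)\int(a+rb)_+^{n-1}\,d\mu_\lambda(a,b)\,d\lambda.
\end{equation}
Let $\iota(a,b)=1$ if $a>0$ or $a=0<b$, and let $\iota(a,b)=0$ otherwise. For $r>0$,
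$$
  (a+rb)_+^{n-1}=\iota(a,b)(a+rb)^{n-1}+1_{\{a(a+rb)<0\}}\,(a+rb)^{n-2}|a+rb|.
$$
The first term is a polynomial in $r$ of degree less than $n$. The second is bounded by $r^{n-1}|b|^{n-1}$ and vanishes for small $r$. Its $\mu_\lambda$-integral is therefore $o(r^{n-1})$ as $r\downarrow0$, and is at most $r^{n-1}\Tr|V|^{n-1}$. Thus, for each $\lambda$, the first term gives the one-sided Taylor polynomial of the inner integral in (\ref{F:spline}). Its coefficients are measurable and locally bounded in $\lambda$. By dominated convergence, it also gives the Taylor polynomial of $\Tr f(H+rV)$. Setting $r=1$, we obtain the required formula with
\begin{equation}\label{F:eta}
  \eta_n(\lambda)=\frac n{(n-2)!}\int w^{n-2}\,d\sigma_\lambda(w),
\end{equation}
where $\sigma_\lambda$ is the image of $1_{\{a(a+b)<0\}}|a+b|\,\mu_\lambda$ under the map $w=a+b$.

On the set $\{a(a+b)<0\}$, the number $w$ has the sign of $b$ and $|w|\leq|b|$. So $\sigma_\lambda$ is a positive measure on $[-\|V\|,\|V\|]$, and on $[0,\|V\|]$ if $V\geq0$. This proves the statement about signs. It also shows that $\eta_n$ is bounded and that
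\begin{equation}\label{F:large}
  \int_{|w|>\delta}|w|^{n-2}\,d\sigma_\lambda\leq\frac1\delta\int|b|^n\,d\mu_\lambda\leq\frac1\delta\Tr|V|^n.
\end{equation}
If $|\lambda|>\|H\|+\|V\|$, then $a(a+b)\geq0$ almost everywhere and $\sigma_\lambda=0$. Hence $\eta_n$ has compact support, and the trace formula extends to all smooth $f$. Taking $f(x)=x^n$ gives $\int\eta_n=\Tr V^n/n!$.

The measure $\sigma_\lambda$ does not depend on $n$, and by (\ref{F:eta}) its moments are measurable in $\lambda$. So $\sigma=\int\sigma_\lambda\,d\lambda$ is a well defined positive measure with compact support, and
$$
  \int w^{l-2}\,d\sigma=\frac{\Tr V^l}{l^2(l-1)},\qquad l=2,3,\ldots
$$
The function $\kappa(\theta)=1-\theta+\theta\log\theta$ takes values in $[0,1]$ for $0<\theta\leq1$, and $\int_0^1\theta^{l-2}\kappa(\theta)\,d\theta=1/(l^2(l-1))$. A compactly supported measure is determined by its moments, so
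$$
  \int g\,d\sigma=\sum_vv^2\int_0^1g(v\theta)\kappa(\theta)\,d\theta,
$$
where $v$ runs over the eigenvalues of $V$ with multiplicity. Taking $g(w)=|w|^{n-2}$, we get
$$
  \|\eta_n\|_1\leq\frac n{(n-2)!}\cdot\frac{\Tr|V|^n}{n^2(n-1)}=\frac{\Tr|V|^n}{n!}.
$$
Similarly, $\int_{|w|\leq\delta}|w|^{n-2}\,d\sigma\leq\sum_v|v|^{n-1}\min(|v|,\delta)$. With (\ref{F:large}), this gives (\ref{F:ui}).
\end{proof}

\begin{thm}\label{T:Kop}
Let $(\clN,\tau)$ be a semifinite von Neumann algebra, let $H=H^*$ be affiliated with $\clN$, and let $V=V^*\in\clL^n(\clN,\tau)$, where $n\geq2$. There is a unique $\eta_n\in L^1(\R)$ such that
$$
  \tau(R_n(f;H,V))=\int_\R f^{(n)}(\lambda)\eta_n(\lambda)\,d\lambda,\qquad f\in W_n(\R),
$$
and
$$
  \|\eta_n\|_1\leq\frac{\tau(|V|^n)}{n!}.
$$
If $n$ is even or $V\geq0$, then $\eta_n\geq0$ and equality holds.
\end{thm}

\begin{proof}
Take $H_k,V_k,c_k$ from Theorem~\ref{T:semi}, and let $\eta^{(k)}$ be $c_k$ times the function of Lemma~\ref{L:matrix} for $(H_k,V_k)$. By (\ref{F:Phi}),
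$$
  \int e^{is\lambda}\eta^{(k)}(\lambda)\,d\lambda=c_k\Phi_n(s;H_k,V_k)\longrightarrow\Phi_n(s;H,V).
$$
Also $\limsup\|\eta^{(k)}\|_1\leq\tau(|V|^n)/n!$. A subsequence of the measures $\eta^{(k)}d\lambda$ therefore converges in $C_0(\R)^*$ to a measure $\eta$ of total variation at most $\tau(|V|^n)/n!$. The convergence of the Fourier transforms is bounded, so $\int e^{is\lambda}d\eta=\Phi_n(s;H,V)$ for almost all $s$. By continuity this holds for all $s$.

For an open set $O$, lower semicontinuity, (\ref{F:ui}) and Theorem~\ref{T:semi}(ii) give
$$
  |\eta|(O)\leq\frac n{(n-2)!}\Bigl(\tau\bigl(|V|^{n-1}\min(|V|,\delta)\bigr)+\frac{|O|}\delta\tau(|V|^n)\Bigr).
$$
The first term tends to zero with $\delta$. Hence $\eta$ is absolutely continuous, and we let $\eta_n$ be its density. The trace formula follows from (\ref{F:Phi}) and Fubini's theorem, and uniqueness from the injectivity of the Fourier transform.

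If $V\geq0$, then $V_k\geq0$ by Theorem~\ref{T:semi}(i). In that case, or if $n$ is even, all $\eta^{(k)}$ are nonnegative. Then $\eta_n\geq0$ and $\|\eta_n\|_1=\Phi_n(0;H,V)=\tau(|V|^n)/n!$.
\end{proof}

\begin{cor}
Under the assumptions of Theorem~\ref{T:Kop}, for $f\in W_n(\R)$ and $r\in\R$,
$$
  \Bigl|\tau\Bigl(\frac{d^n}{dr^n}f(H+rV)\Bigr)\Bigr|\leq\|f^{(n)}\|_\infty\,\tau(|V|^n).
$$
The trace on the left is nonnegative if $f^{(n)}\geq0$ and either $n$ is even or $V\geq0$.
\end{cor}

\begin{proof}
We may assume that $r=0$. By Duhamel's formula, (\ref{F:Phi}) and dominated convergence, the trace is the limit of $n!\,\eps^{-n}\tau(R_n(f;H,\eps V))$ as $\eps\downarrow0$. Now apply Theorem~\ref{T:Kop} to $\eps V$.
\end{proof}

\section{Partition functions and noncommutative $L^p$-spaces}\label{S:BMV}

We finish with two applications to algebras which need not have a trace. Both use Haagerup's reduction theorem \cite[Sections 2 and 3]{HJX}, which we recall.

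Let $\phi$ be a faithful normal state on $\clM$. There is a von Neumann algebra $\clR\supset\clM$ with a faithful normal state $\hat\phi$ extending $\phi$, and there is an increasing sequence of von Neumann subalgebras $\clR_k$ with weakly dense union. The algebras $\clM$ and $\clR_k$ are the ranges of $\hat\phi$-preserving normal conditional expectations. On $\clR_k$ one has $\hat\phi=\tau_k(e^{H_k}\,\cdot\,)$, where $\tau_k$ is a faithful normal finite trace and $H_k=H_k^*\in\clR_k$. For $1\leq p<\infty$, the space $L^p(\clM)$ embeds isometrically in the closure of an increasing union of spaces isometric to $L^p(\clR_k,\tau_k)$.

Let $\zeta_\phi$ be the cyclic vector of $\phi$ and $\Delta_\phi$ its modular operator. For $V=V^*\in\clM$, Araki's partition function is
$$
  Z_\phi(V)=\bigl\|e^{(\log\Delta_\phi+V)/2}\zeta_\phi\bigr\|^2.
$$
It equals $\tau(e^{H+V})$ when $\phi=\tau(e^H\,\cdot\,)$. It is continuous under strong convergence of bounded sequences of self-adjoint operators $V$ \cite[Theorem 5.1]{DJP}.

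Stahl's theorem \cite{St} states that, for Hermitian matrices $H$ and $V$, the function $r\mapsto\Tr e^{H+rV}$ is the Laplace transform of a positive measure on the convex hull of the spectrum of $V$.

\begin{thm}\label{T:BMV}
Let $\phi$ be a faithful normal state on a von Neumann algebra $\clM$, let $V=V^*\in\clM$, and let $I$ be the convex hull of the spectrum of $V$. There is a probability measure $\nu$ on $I$ such that
$$
  Z_\phi(rV)=\int_Ie^{rv}\,d\nu(v),\qquad r\in\R.
$$
In particular, $r\mapsto\tau(e^{H+rV})$ is the Laplace transform of a positive measure on $I$ for all self-adjoint $H,V$ in a tracial algebra.
\end{thm}

\begin{proof}
By weak compactness, the Laplace transforms of finite positive measures on $I$ form a set closed under pointwise limits of sequences. The tracial case therefore follows from Stahl's theorem and Corollary~\ref{C:model}.

In general, let $V_k$ be the conditional expectation of $V$ onto $\clR_k$. The spectrum of $V_k$ lies in $I$, and $V_k\to V$ strongly. If a subalgebra is the range of a $\hat\phi$-preserving conditional expectation, then its cyclic subspace reduces $\Delta_{\hat\phi}$, and the restriction is the modular operator of the subalgebra. Hence
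$$
  Z_\phi(rV)=Z_{\hat\phi}(rV)=\lim_{k\to\infty}Z_{\hat\phi}(rV_k)=\lim_{k\to\infty}\tau_k\bigl(e^{H_k+rV_k}\bigr),
$$
and the tracial case applies to each term. The mass of $\nu$ is $Z_\phi(0)=1$.
\end{proof}

Hanner's inequality for Schatten classes was conjectured by Ball, Carlen and Lieb \cite{BCL}, who proved it for $p\leq4/3$ and $p\geq4$. For matrices, the full conjecture and the next theorem are due to Hein\"avaara \cite{He}.

\begin{thm}\label{T:Hanner}
Let $\clM$ be a von Neumann algebra and $1\leq p<\infty$. Every two-dimensional real subspace of $L^p(\clM)$ is isometric to a subspace of a commutative $L^p$-space. In particular, for $X,Y\in L^p(\clM)$ and $p\leq2$,
$$
  \|X+Y\|_p^p+\|X-Y\|_p^p\geq(\|X\|_p+\|Y\|_p)^p+\bigl|\|X\|_p-\|Y\|_p\bigr|^p,
$$
and the reverse inequality holds for $p\geq2$.
\end{thm}

\begin{proof}
Let $\mathcal K$ be the cone of functions $(x,y)\mapsto\int|xa+yb|^p\,d\nu(a,b)$ on $\R^2$, where $\nu$ is a finite positive measure on the unit circle. The values at $(1,0)$ and $(0,1)$ control the mass of $\nu$, so $\mathcal K$ is closed under pointwise limits of sequences. We must show that $(x,y)\mapsto\|xX+yY\|_p^p$ belongs to $\mathcal K$.

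For Hermitian matrices this follows from Theorem~\ref{T:Hein}, on projecting the measure $|(a,b)|^p\mu$ radially to the circle. By Corollary~\ref{C:model} it holds for self-adjoint elements of any tracial algebra. Replacing $X$ by $\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$, and $Y$ likewise, removes the assumption of self-adjointness. The general case follows by density and the reduction theorem. The inequalities are now those of Hanner in $L^p(\nu)$.
\end{proof}

\end{document}
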